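\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\rr}{\mathbf r}
\newcommand{\DD}{\mathrm D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title{Strong mixing at rate $1/\log t$ for the hyperbola billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the billiard flow in the region $|xy|\le1$ is strongly mixing in the sense of Krickeberg, with exact rate $(16\pi\log t)^{-1}$, for continuous compactly supported observables. For Lipschitz observables we also obtain an error term. To our knowledge, this is the first exact mixing rate for a billiard with an infinite cusp. The proof uses no Young tower. It rests on: 1) a bound on the total variation of the stable and unstable slopes, uniform in the depth of the excursions into the cusps; 2) a quantitative form of local ergodicity derived from this bound.
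\end{abstract}

\section{Introduction and main result}

This paper concerns a point particle moving at unit speed in
\[
Q=\{(x,y)\in\mathbb R^2:\ |xy|\le1\},
\]
with elastic reflections at the four branches of hyperbola that bound $Q$, which we call the \emph{walls}. This table and its quotients by reflections are known as the \emph{hyperbola billiard}. It is the hard wall version of the potential $x^2y^2$ \cite{Simon}, and it has been a standard model of quantum chaos since the work of Sieber and Steiner \cite{SS}. It has four infinite cusps, or \emph{horns}, along the axes.

The phase space $\cM$ consists of the pairs $(q,v)$ with $q\in Q$ and $v=(\cos\theta,\sin\theta)$, incoming and outgoing velocities being identified at the walls. The billiard flow $\phi_t(q,v)=(q_t,v_t)$ preserves $d\mu=dq\,d\theta$. This measure is infinite: the set $\cB_R=\{|q|\le R\}\subset\cM$ satisfies
\begin{equation}\label{vol}
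\mu(\cB_R)=16\pi\log R+O(1),\qquad R\ge1 .
\end{equation}

Following Krickeberg \cite{Kr}, a flow preserving an infinite measure is called strongly mixing with rate $1/a_t$ if $a_t\int f\cdot g\circ\phi_t\,d\mu\to\int f\,d\mu\int g\,d\mu$ for a rich class of observables. The prototype of the rate $1/\log t$ is Erickson's renewal theorem \cite{Er} for waiting times with tail of order $1/t$. Melbourne and Terhesiu \cite{MT} extended such renewal theorems to flows with a good inducing scheme and regularly varying return time.

Much less is known for billiards with infinite cusps. Lenci \cite{L1,L2} proved hyperbolicity and ergodicity for a class of tables with one cusp. Arbieto, Markarian, Pacifico and Soares \cite{AMPS} showed that correlations for the collision map of such tables tend to zero, and gave a polynomial lower bound for the cusp $y=1/(1+x)$. Recently, Lenci, P\`ene and Zhang \cite{LPZ} obtained distributional limit theorems for Birkhoff sums and integrals in tables with cusps $|y|\le cx^{-\beta}$. They assume that the asymptote of each cusp, followed backwards, meets a wall, and for the flow they exclude $\beta=1$. The hyperbola billiard violates both conditions. Its horns face each other, so a deep excursion is followed at once by another of comparable depth.

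We are not aware of any asymptotic formula for correlations in a table with an infinite cusp. Our main result provides one.

\begin{thm}\label{main}
Let $f,g:Q\times\mathbb S^1\to\mathbb R$ be bounded, compactly supported and almost everywhere continuous. Then
\[
\lim_{t\to\infty}\ \log t\int f\cdot g\circ\phi_t\,d\mu=\frac1{16\pi}\int f\,d\mu\int g\,d\mu .
\]
If moreover $f$ and $g$ are Lipschitz, then
\begin{equation}\label{rate}
\int f\cdot g\circ\phi_t\,d\mu=\frac{\int f\,d\mu\int g\,d\mu}{16\pi\log t}+O\Big(\frac{\log\log t}{(\log t)^2}\Big).
\end{equation}
\end{thm}

The supports may contain initial conditions of arbitrarily long excursions. By unfolding, the limit formula also holds in the tables $\{x,y\ge0,\ xy\le1\}$ and $\{0\le y\le x,\ xy\le1\}$, with $4\pi$ and $2\pi$ in place of $16\pi$. The proof gives the following limit laws as well.

\begin{cor}\label{laws}
The flow is conservative and ergodic. With respect to any probability measure absolutely continuous with respect to $\mu$, as $t\to\infty$:
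\begin{itemize}
\item[(a)] $\log(1+|q_t|)/\log t$ converges in distribution to the uniform law on $[0,1]$;
\item[(b)] for $g\in L^1(\mu)$, $\frac{16\pi\log t}{t}\int_0^tg\circ\phi_r\,dr$ converges in probability to $\int g\,d\mu$.
\end{itemize}
\end{cor}

The proof of Theorem~\ref{main} has three main ingredients.
\begin{enumerate}
\item A bound on the variation of the stable and unstable slopes, Proposition~\ref{BV}. For smooth volume preserving Anosov flows in dimension three the weak stable and unstable bundles are $C^1$ \cite{HK}. In a billiard the slopes jump along many curves, but we show that the jumps are summable. Bounded variation was used in place of homogeneity strips, for expanding maps, in \cite{Li}.
\item A smoothing estimate, Proposition~\ref{smooth}, obtained from the div--curl lemma of Murat and Tartar \cite{Mu,Ta}. It makes the $L^2$ norm of a smoothed density almost decreasing in time.
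\item A rigidity estimate, Proposition~\ref{rigid}: a function close both to an observable of the remote past and to one of the remote future is nearly constant. This is a quantitative version of Sinai's local ergodicity \cite{Si,SC}. Its proof uses the commutator estimate of DiPerna and Lions \cite{DL} and the contact structure.
\end{enumerate}
The uniformity in the first item uses the fact that the horns face each other. We make no claim about the tables of \cite{LPZ}.

Section~\ref{sec:geo} describes the excursions into the horns, with one computation deferred to Appendix~\ref{app}. Section~\ref{sec:stat} states the smoothing and rigidity estimates, and Section~\ref{sec:mix} deduces Theorem~\ref{main} and Corollary~\ref{laws} from them. The three ingredients are proved in Sections~\ref{sec:BV}, \ref{sec:smooth} and~\ref{sec:rigid}.

\paragraph{Notation}
The letters $c,C$ denote positive constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. We write $\langle f,g\rangle=\int fg\,d\mu$, and we omit $d\mu$ in integrals over $\cM$. The time reversal is $\iota(q,v)=(q,-v)$.

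\section{Notations and excursions into the horns}\label{sec:geo}

\subsection{Notations and classical facts}

We refer to \cite[Chapters 2, 3]{CM} for the facts in this subsection. The flow is continuous on $\cM$. Tangencies are counted as collisions, and a \emph{flight} is a segment between consecutive collisions. We discard the four orbits along the axes.

Write $q=p\,v^\perp+s\,v$, where $v^\perp=(-\sin\theta,\cos\theta)$. Then $d\mu=dp\,d\theta\,ds$, and between collisions the flow is generated by $\partial_s$. Collisions are parametrized by arclength $\rr$ and the angle $\varphi$ with the normal. The \emph{flux} is the measure $dp\,d\theta$ on a section $\{s=\mathrm{const}\}$, and $\cos\varphi\,d\rr\,d\varphi$ on collisions. It is preserved by hitting maps. The curvature of the walls is $K=2|q|^{-3}$, so $|dK/d\rr|\le3K/|q|$.

A tangent vector is \emph{horizontal} if $ds=p\,d\theta$. It is then determined by $J=dp+s\,d\theta$ and $J'=d\theta$. Along an orbit with transversal collisions at times $t_j$, horizontal vectors remain horizontal. Up to a common change of sign of $(J,J')$ at each collision, they solve
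\begin{equation}\label{jacobi}
J''=\sum_j\cR_jJ(t_j)\,\delta_{t_j},\qquad\cR_j=2K_j/\cos\varphi_j .
\end{equation}
The corresponding variations of the $j$th collision satisfy
\begin{equation}\label{var}
|d\rr_j|=\frac{|J(t_j)|}{\cos\varphi_j},\qquad|dt_j|\le\frac{|J(t_j)|}{\cos\varphi_j},\qquad|d\varphi_j|=\tfrac12|J'(t_j^-)+J'(t_j^+)| .
\end{equation}

\subsection{Passes, runs and blocks}

Let $\theta_0$ be one of the four axial directions. If $\lambda=\max(|p|,|\theta-\theta_0|^{1/2})$ is positive and small enough, the line $(p,\theta)$ contains a flight through its point $s=0$. We call it a \emph{pass of scale} $\lambda$. Solving $|xy|=1$ along the line shows that its ends lie in opposite horns, with $|q|\asymp1/\lambda$ and $\cos\varphi\le C\lambda^2$. The passes of scale at most $\lambda$ have flux $16\lambda^3$.

A \emph{run} is a maximal string of consecutive collisions with the two walls that bound one horn. Its \emph{depth} is the supremum of the coordinate of these collisions along the axis of that horn. A run is \emph{deep} if its depth is at least a large constant $X_0$. Its \emph{size} $\ell$ is then the cube root of its depth. The next lemma is proved in Appendix~\ref{app}. Closely related estimates appear in \cite{CM2,AMPS,LPZ}.

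\begin{lemma}\label{runs}
If $X_0$ is large enough, every deep run is finite, and the following hold.
\begin{itemize}
\item[(a)] A deep run of size $\ell$ is preceded and followed by passes of scale $\asymp1/\ell$. Its first and last collisions satisfy $|q|\asymp\ell$. All its other collisions satisfy $|q|\ge c\ell$ and $\cos\varphi\ge c\ell^{-2}$.
\item[(b)] It has at most $C\ell^6$ collisions and lasts a time $\asymp\ell^3$. For every $\rho$, it spends a time at most $C\rho$ in $\cB_\rho$.
\item[(c)] Every flight of the billiard, from $q$ to $q'$, satisfies $|q|\asymp|q'|$ and $|q-q'|\ge c/|q|$. At both of its ends, $\cR\ge c|q-q'|/|q|^2$.
\end{itemize}
\end{lemma}

The \emph{blocks} of an orbit are its deep runs and its remaining single collisions. We give the latter size $1$. The size of a collision is the size of its block. The first and last collisions of a block are called \emph{outer}, and the others \emph{inner}. Outer collisions satisfy $|q|\asymp\ell$ and $\cos\varphi\le C\ell^{-2}$. Tangencies are outer.

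The \emph{clock} of a flight from $q$ to $q'$ is $|q-q'|/|q|$, and clocks of consecutive flights are added. By Lemma~\ref{runs}(c), the clock of a flight is bounded, and $|\log(|q'|/|q|)|$ is at most $C$ times the clock.

\begin{lemma}\label{clock}
\begin{itemize}
\item[(a)] A flight joining two blocks has clock at least $c$. A deep run of size $\ell$ has clock at least $c\log\ell$.
\item[(b)] If collisions of sizes $\ell,\ell'$ are separated by clock $\sigma$, then $|\log(\ell/\ell')|\le C(1+\sqrt\sigma)$.
\item[(c)] Let $Y$ solve \eqref{jacobi}, with $Y>0\ge Y'$ before time $t_n$. Let $\sigma_j$ be the clock between the first and $j$th collisions. Then $Y$ and $|Y'|$ are nonincreasing, and for $j\le n$,
\[
Y(t_j)\le Ce^{-c\sigma_j}Y(t_1),\qquad|Y'(t_j^-)|\le Ce^{-c\sigma_j}|Y'(t_1^-)| .
\]
If $Y(t_n)=0$, then also $Y(t_j)\le C|q_j|\,|Y'(t_j^+)|$ for $j<n$.
\end{itemize}
\end{lemma}

\begin{proof}
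A flight joining two blocks is a pass or lies in a bounded region. During a deep run, $|q|$ grows from order $\ell$ to order $\ell^3$. This gives (a).

Consecutive blocks have comparable sizes, since they are joined by a flight between outer collisions. Hence, if $\Delta=|\log(\ell/\ell')|$ is large, there are at least $c\Delta$ intermediate blocks of size at least $e^{\Delta/2}$. By (a), $\sigma\ge c\Delta^2$, which gives (b).

For (c), group the flights into stretches whose clock lies in $[1,C]$. Consider two consecutive stretches $[a,b]$ and $[b,e]$, the first starting at distance $\rho$ from the origin. All their collisions satisfy $|q|\asymp\rho$, and both last a time $\asymp\rho$. By Lemma~\ref{runs}(c), the sum of $\cR$ over the initial points of the flights of a stretch is at least $c/\rho$. The same is true for the final points. Therefore
\[
\begin{aligned}
|Y'(a^+)|-|Y'(b^+)|&\ge cY(b)/\rho,&\qquad Y(b)&\ge c\rho|Y'(e^-)|,\\
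Y(a)-Y(b)&\ge c\rho|Y'(b^-)|,&|Y'(b^-)|&\ge cY(e)/\rho .
\end{aligned}
\]
So both $|Y'|$ and $Y$ drop by a fixed factor over $[a,e]$. For the last assertion, start a stretch at $a=t_j$. Combine the first inequality with $Y(a)-Y(b)\le C\rho|Y'(a^+)|$. If $t_n$ is reached by the end of the stretch, the latter inequality with $b=t_n$ suffices.
\end{proof}

\section{Statements of the smoothing and rigidity estimates}\label{sec:stat}

From now on $t$ is large and $L=\log t$.

\begin{defn}
Let $A\ge1$. A function $g:Q\times\mathbb S^1\to[0,1]$ is \emph{admissible with constant $A$} if it is compactly supported, $A$-Lipschitz, and independent of $v$ near $\partial Q$. A \emph{future observable with constant $A$} is a function
\[
G=\Phi\Big(\int g\circ\phi_r\,d\nu(r)\Big),
\]
where $g$ is admissible with constant $A$, $\nu$ is a compactly supported probability measure on $[0,\infty)$, and $\Phi:[0,1]\to[0,1]$ is $1$-Lipschitz with $\Phi(0)=0$. \emph{Past observables} are defined with $\phi_{-r}$ in place of $\phi_r$.
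\end{defn}

The two classes are exchanged by $\iota$. The first estimate says that a past observable can be smoothed, at a polynomial scale, without changing its correlation with the future.

\begin{prop}[Smoothing]\label{smooth}
There are a constant $C_0$ and self-adjoint operators $P_\delta$ on $L^2(\mu)$, depending on $t$, with $0\le P_\delta\le1$ and the following properties. Let $F$ be a past observable with constant $A$, supported in $\cB_R$ with $R\le4t$. Let $0<\delta\le t^{-C_0}/A$. Then:
\begin{itemize}
\item[(a)] $P_\delta F$ is admissible with constant $t^{C_0}/\delta$, and is supported in $\cB_{R+1}$;
\item[(b)] $|\langle F-P_\delta F,G\rangle|\le C/t$ for every future observable $G$ with constant $A$.
\end{itemize}
\end{prop}

Fix a smooth probability density $\varrho$ supported in $[0,L^{-20}]$, with $\|\varrho^{(i)}\|_{L^1}\le CL^{20i}$ for $i\le2$. Set $\cA F=\int\varrho(r)F\circ\phi_{-r}\,dr$.

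\begin{prop}[Rigidity]\label{rigid}
There is $B_0\ge12$, and for every $B\ge1$ there is $B'$, such that the following holds for large $t$. Let $X\ge\sqrt t$ and $XL^{B'}\le T\le t$. Let $U_-,U_+$ be admissible with constant $\exp(L^B)$, and assume that
\[
\|U_-\circ\phi_{-T}-U_+\circ\phi_T\|_2\le L^{-B_0}.
\]
Then there is $a\in[0,1]$ with $\int_{\cB_{2X}}|\cA(U_+\circ\phi_T)-a|\le L^{-11}$.
\end{prop}

It is important that $B_0$ does not depend on $B$.

\section{Proof of mixing (Theorem~\ref{main})}\label{sec:mix}

In this section we assume Propositions~\ref{smooth} and~\ref{rigid}. Constants may depend on the exponent $B\ge5$. We set $\eps=(\log L)/L$. We let $\chi_X$ be a $1$-Lipschitz function of $|q|$ with values in $[0,1]$, equal to $1$ on $\cB_X$ and supported in $\cB_{2X}$.

\subsection{Local equilibrium}

\begin{lemma}\label{equil}
For every $B$ there is $B_1\ge B$ with the following property. Let $X\ge\sqrt t$ and $XL^{B_1}\le S\le t$. Let $F$ be a past observable with constant $\exp(L^B)$, supported in $\cB_t$. For all $\tau$ in a subset of $[0,S]$ of measure at least $3S/4$, there are $a\in[0,1]$ and a function $U=P_\delta(F\circ\phi_{-\tau})$, admissible with constant $\exp(L^{B_1})$, such that
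\begin{itemize}
\item[(i)] $|\langle F\circ\phi_{-\tau}-U,G\rangle|\le C/t$ for every future observable $G$ with constant $\exp(L^B)$;
\item[(ii)] $\int_{\cB_{2X}}|\cA U-a|\le L^{-10}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m=\lceil L^{2B_0+2}\rceil$ and $T=S/m$, and fix $\tau_0\in[0,T)$. For $0\le k<m$, set
\[
F_k=F\circ\phi_{-\tau_0-kT},\qquad\delta_k=t^{-2C_0(m-k)}e^{-L^B},\qquad U_k=P_{\delta_k}F_k,\qquad N_k=\langle U_k,F_k\rangle .
\]
Each $U_k$ satisfies (i), and is admissible with constant $t^{C_0}/\delta_k\le\exp(L^{B+2B_0+4})$. Also $\|U_k\|_2^2\le N_k\le\|F\|_2^2\le CL$.

The choice of $\delta_k$ allows us to apply Proposition~\ref{smooth}(b) to $F_k$ and the future observable $U_{k+1}\circ\phi_T$. This gives
\[
N_{k+1}=\langle U_{k+1}\circ\phi_T,F_k\rangle=\langle U_{k+1}\circ\phi_T,U_k\rangle+O(1/t).
\]
Hence $e_k=\|U_{k+1}\circ\phi_T-U_k\|_2$ satisfies $e_k^2\le N_k-N_{k+1}+C/t$, and $\sum_ke_k^2\le CL$. For at least $3m/4$ indices $k\in[1,m-2]$ we therefore have
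\[
\|U_{k-1}\circ\phi_{-T}-U_{k+1}\circ\phi_T\|_2\le e_{k-1}+e_k\le C(L/m)^{1/2}\le L^{-B_0}.
\]
If $B_1$ is large enough, Proposition~\ref{rigid} applies with $U_\pm=U_{k\pm1}$. Replacing $U_{k+1}\circ\phi_T$ by $U_k$ in its conclusion costs at most $CL^{1/2}e_k$, so $U_k$ satisfies (ii). It remains to let $\tau_0$ vary.
\end{proof}

\subsection{Control of the mass far out in the horns}

\begin{lemma}\label{slow}
Let $X,S$ be as in Lemma~\ref{equil}. Let $H$ be a future observable with constant $\exp(L^B)$, supported in $\cB_t$, with $\|H\circ\phi_r-H\|_\infty\le L^{-11}$ for $0\le r\le2S$. If $f$ is admissible with constant $\exp(L^B)$ and supported in $\cB_{2X}$, then
\[
\langle f,H\rangle\le\frac CL\int H\int f+CL^{-10}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{equil} to $F=H\circ\iota$. Use (i) with $G=\int\varrho(r)f\circ\iota\circ\phi_r\,dr$, and then (ii). This gives
\[
\langle\cA(F\circ\phi_{-\tau}),f\circ\iota\rangle=a\int f+O(L^{-10}).
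\]
Since $\cA(F\circ\phi_{-\tau})=F+O(L^{-11})$ uniformly and $\int f\le CL$, we obtain $\langle f,H\rangle=a\int f+O(L^{-10})$. Here $a$ does not depend on $f$. The choice $f=\chi_X$ shows that $a\le C(\int H+L^{-10})/L$.
\end{proof}

\begin{lemma}\label{decomp}
For every $B$ there is $B_2\ge B$ with the following property. Let $\sqrt t\le X\le tL^{-B_2}$. Let $f$ be admissible with constant $\exp(L^B)$ and supported in $\cB_X$. Then there are $\tau\in[0,XL^{B_2}]$, $a\in[0,1]$ and a function $R$, admissible with constant $\exp(L^{B_2})$ and supported in $\cB_{XL^{B_2}}$, such that
\begin{equation}\label{mass}
\int R\le C\eps\int f+CL^{-10},\qquad a\int\chi_X=\int f-\int R+O(L^{-10}).
\end{equation}
Moreover, for all $r\ge\tau$ and all admissible $g$ with constant $L^5$,
\begin{equation}\label{split}
\langle f,g\circ\phi_r\rangle=\langle a\chi_X+R,\ g\circ\phi_{r-\tau}\rangle+O(L^{-10}).
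\end{equation}
\end{lemma}

\begin{proof}
Let $B_2=B_1+13$ and $S=XL^{B_1+12}$. Let $\psi$ be a $1$-Lipschitz function of $|q|$ with values in $[0,1]$, equal to $1$ on $[X,2S]$ and supported in $[X/2,3S]$. By \eqref{vol}, $\int\psi\le C\log L$.

The future observable $H=S^{-1}\int_0^S\psi\circ\phi_r\,dr$ satisfies $\|H\circ\phi_r-H\|_\infty\le2r/S$. Lemma~\ref{slow}, applied with $XL^{B_1}$ in place of $S$, gives
\[
\frac1S\int_0^S\langle f\circ\phi_{-\tau},\psi\rangle\,d\tau=\langle f,H\rangle\le C\eps\int f+CL^{-10}.
\]
By Markov's inequality, there is $\tau\in[0,S]$ for which Lemma~\ref{equil} applies to $F=f$ and the integrand is at most twice this bound. Let $U$ and $a$ be given by that lemma, and set $R=(1-\chi_X)U$. As $U$ is supported in $\cB_{2S}$, we have $\int R\le\langle U,\psi\rangle$. So (i) gives the first part of \eqref{mass}.

Let $G=g\circ\phi_{r-\tau}$. By (i),
\[
\langle f,g\circ\phi_r\rangle=\langle U,\chi_XG\rangle+\langle R,G\rangle+O(1/t).
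\]
The function $\chi_XG$ is $2L^5$-Lipschitz along the flow. Hence replacing $U$ by $\cA U$ changes the first term by $O(L^{-14})$. Now (ii) gives \eqref{split}. The second part of \eqref{mass} is the case $g=\chi_t$, $r=\tau$.
\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to prove \eqref{rate} for Lipschitz $f,g$ with values in $[0,1]$. The general case then follows by linearity and approximation from above and below. Cutting off $f$ and $g$ in an $L^{-3}$-neighbourhood of the walls changes both sides by $O(L^{-3})$. So we may assume that they are admissible with constant $L^5$.

Let $X=tL^{-B_*}$, with $B_*$ a large constant. Apply Lemma~\ref{decomp} three times: to $f$ with radius $X$, then to the remainder $R_1$, then to the next remainder $R_2$. The exponent $B$ and the radius increase at each step, and we choose $B_*$ so that all radii and time shifts are at most $t/L$. By \eqref{vol} and \eqref{mass},
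\[
a_1=\frac{\int f}{16\pi L}+O(\eps/L),\qquad a_2,a_3=O(\eps/L),\qquad\int R_3=O(\eps^3)=O(\eps/L).
\]
The pairings that multiply $a_2$ and $a_3$ are at most $\int g$. Therefore, for some $t_1\in[t/2,t]$,
\begin{equation}\label{first}
\langle f,g\circ\phi_t\rangle=a_1\langle\chi_X,g\circ\phi_{t_1}\rangle+O(\eps/L).
\end{equation}
By time reversal and one more application of Lemma~\ref{decomp}, there is $t_2\in[0,t]$ with
\[
\langle\chi_X,g\circ\phi_{t_1}\rangle=\langle g\circ\iota,\chi_X\circ\phi_{t_1}\rangle=\Big(\frac{\int g}{16\pi L}+O(\eps/L)\Big)\langle\chi_X,\chi_X\circ\phi_{t_2}\rangle+O(\eps).
\]
For $|r|\le t$ we have $0\le\chi_X\circ\phi_r\le1_{\cB_{3t}}$, so \eqref{vol} gives
\begin{equation}\label{fill}
\|\chi_X\circ\phi_r-1_{\cB_{3t}}\|_1=O(\log L).
\end{equation}
Thus $\langle\chi_X,\chi_X\circ\phi_{t_2}\rangle=16\pi L+O(\log L)$, and $\langle\chi_X,g\circ\phi_{t_1}\rangle=\int g+O(\eps)$. Substituting in \eqref{first} proves \eqref{rate}.
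\end{proof}

\begin{proof}[Proof of Corollary~\ref{laws}]
By density, we may take the initial density to be a multiple of a fixed admissible function $f$.

For (a), let $\Phi:\mathbb R\to[0,1]$ be Lipschitz and $g=\chi_{3t}\,\Phi(\log(1+|q|)/L)$. One application of Lemma~\ref{decomp} and \eqref{fill} give
\[
\langle f,g\circ\phi_t\rangle=a_1\int_{\cB_{3t}}g+O(\eps).
\]
By \eqref{vol}, this converges to $\int f\int_0^1\Phi$.

For (b), first let $g$ be a fixed admissible function. Set $m=\int g$ and $Z=\frac{16\pi L}{t/2}\int_0^{t/2}g\circ\phi_r\,dr$. Then $\int Z=16\pi Lm$, and \eqref{rate} gives $\int Z^2=16\pi Lm^2+O(\log L)$. Hence $\int_{\cB_t}(Z-m)^2=O(\log L)$, and $\int(Z-m)_+=O(L\eps^{1/2})$. Lemma~\ref{slow} applies to $H=(Z-m)_+/(16\pi L)$, with $X=\sqrt t$ and $S=XL^{B_1}$. It gives $\langle f,(Z-m)_+\rangle\to0$. By \eqref{rate}, also $\langle f,Z-m\rangle\to0$. So $\langle f,|Z-m|\rangle\to0$, which is (b) for admissible $g$. In particular, the flow is conservative.

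Fix a positive $g_0\in L^1(\mu)$. By Hopf's ratio ergodic theorem \cite{Aa}, for every $g\in L^1(\mu)$ the ratio of the Birkhoff integrals of $g$ and $g_0$ converges almost everywhere. The limit $E(g)$ is the conditional expectation of $g/g_0$ on the invariant sets, for the measure $g_0\mu$. By the case just proved, $E(g)=W\int g$ for admissible $g$, with a function $W$ independent of $g$. By density this holds for all $g\in L^1(\mu)$, and $g=g_0$ shows that $W$ is constant. This proves ergodicity, and extends (b) to $L^1(\mu)$.
\end{proof}

\section{Variation of the stable and unstable slopes}\label{sec:BV}

\subsection{Patches and boxes}

\begin{defn}
A \emph{patch} with parameters $0<\lambda\le1\le\Lambda$ is an injective map $z:\cD\to\cM$, with $\cD\subset[-\Lambda,\Lambda]^2$ open, of the form
\[
z(\xi)=(q_0+\lambda\xi_1v^\perp+s_0v,\ v),\qquad\theta=\theta_0+\lambda^2\xi_2,\qquad|s_0|\le\Lambda/\lambda .
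\]
We require that each $z(\xi)$ lie inside a flight. For both ends of this flight, the distance to $z(\xi)$, the distance to the origin and the size must lie in $[1/(\Lambda\lambda),\Lambda/\lambda]$.
\end{defn}

The flux on a patch is $\lambda^3d\xi$. A vector $E=(E_1,E_2)$ has horizontal lift
\begin{equation}\label{lift}
E+\lambda^3\xi_1E_2\,\partial_s,\qquad\text{with}\quad J=\lambda E_1+s_0\lambda^2E_2,\quad J'=\lambda^2E_2 .
\end{equation}

We use two special families of patches, called \emph{boxes}. They have $s_0=0$, a common fixed value of $\Lambda$, and a connected inner domain $\cD'\Subset\cD$.

\emph{Horn boxes} have $q_0=0$, an axial direction $\theta_0$, and $\lambda=2^{-j}$ with $j\ge j_0$, where $j_0$ is large. With $|\xi|_*=\max(|\xi_1|,|\xi_2|^{1/2})$, we take
\[
\cD=\{\tfrac14<|\xi|_*<4\},\qquad\cD'=\{\tfrac12<|\xi|_*<2\}.
\]
Their points lie on passes of scale $\asymp\lambda$, which are preceded and followed by deep runs. Let $\Omega_j$ be the union of the passes through $z(\cD')$, for the four boxes of index $j$, and of the runs that follow them. Let $\Omega_*$ be the complement of the sets $\Omega_j$ and of the axial orbits. By Lemma~\ref{runs}, its closure is compact and disjoint from the axial orbits.

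Every interior point off the axial orbits is the centre of a patch with $\lambda=1$, $s_0=0$ and $\cD'\Subset\cD$ two small discs. Flowing $z(\cD')$ for short times gives an open set, its \emph{thickening}. These centres form a connected open set. So we can fix finitely many such patches, the \emph{core boxes}, whose thickenings have a connected union $O$ with two properties: $O$ meets the thickening of each horn box of index $j_0$, and $\Omega_*\subset\bigcup_{|r|\le1}\phi_rO$.

For every box, the time between two visits of an orbit to $z(\cD)$ is at least $c\lambda^{-3}$.

\subsection{The variation bound}

Fix a patch and an integer $n$. If the first $n$ collisions of $z(\xi)$ are transversal, let $Y$ solve \eqref{jacobi} with $Y(0)=1$ and $Y(t_n)=0$. Then $Y>0>Y'$ on $[0,t_n)$. Set $b=-Y'(0)$ and $\beta^s=b/\lambda$. Define $\beta^u$ in the same way from the past orbit. Lemma~\ref{clock}(c) gives $c/\Lambda\le\beta^s,\beta^u\le\Lambda$. The stable and unstable fields are
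\[
E^s=(1+\lambda s_0\beta^s,\,-\beta^s),\qquad E^u=(1-\lambda s_0\beta^u,\,\beta^u).
\]
The horizontal lift of $E^s$ evolves as $\lambda Y$. All our estimates are uniform in $n$. In applications, $n$ is taken so large that $t_n$ exceeds all the times involved in the observables.

A \emph{decreasing graph} $\Gamma$ is the zero set of $d=\xi_1+\xi_2-e(\xi_1-\xi_2)$, with $e$ a $1$-Lipschitz function. \emph{Increasing graphs} are obtained by changing the sign of $\xi_2$. We write $\Gamma_\gamma=\{|d|<\gamma\}$. By Lipschitz extension, a set on which $(\xi_1-\xi_1')(\xi_2-\xi_2')\le0$ always holds lies in a decreasing graph.

\begin{prop}\label{BV}
\begin{itemize}
\item[(a)] On every patch, $\beta^s$ has bounded variation. Its derivative is $\DD\beta^s=\nabla\beta^s\,d\xi+\DD^{\rm j}\beta^s$, where $\DD^{\rm j}\beta^s$ is the jump part, and
\[
\|\nabla\beta^s\|_{L^{3/2}(\cD)}+|\DD^{\rm j}\beta^s|(\cD)\le C\Lambda^C .
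\]
\item[(b)] On a box, for every $k\ge1$, there are at most $Ce^{Ck}$ decreasing graphs outside which $|\DD^{\rm j}\beta^s|$ has mass at most $Ce^{-ck}$.
\item[(c)] On a box, $|\DD\beta^s|(\Gamma_\gamma)\le C\gamma^c$ for every increasing graph $\Gamma$ and every $\gamma\le1$.
\end{itemize}
The same holds for $\beta^u$, with ``increasing'' and ``decreasing'' exchanged.
\end{prop}

\begin{proof}
By time reversal it suffices to treat $\beta^s$. Let $\cS_j$ be the set of $\xi$ whose first tangency is the $j$th collision. In the variables $(p,\tan(\theta/2))$, these sets are cut out of $\cD$ by semi-algebraic sets. So $\bigcup_{j\le n}\cS_j$ is locally a finite union of analytic arcs and points, and $\beta^s$ is analytic off this set. Thus we have to bound the gradient off the arcs and the jumps across them; see \cite{AFP} for the basic facts on such functions.

Call the set of $j\le n$ with $\sigma_j\in[k-1,k)$ the $k$th \emph{window}. It contains at most $C$ outer collisions. By Lemma~\ref{clock}(b), the sizes in this window satisfy
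\begin{equation}\label{window}
\rho_k:=\frac{e^{-C\sqrt k}}{\Lambda\lambda}\le\ell_j\le\frac{\Lambda e^{C\sqrt k}}{\lambda}.
\end{equation}
A flight that crosses the patch has clock at least $c\Lambda^{-2}$. Hence a given collision belongs to the $k$th window of at most $C\Lambda^2$ points $\xi$.

\medskip\noindent\emph{Step 1: the gradient.}
Let $y_j=|Y'(t_j^+)|$ for $0<j<n$, and set $y_0=b$, $y_n=0$. Then $y_{j-1}-y_j=\cR_jY(t_j)$ for $j<n$. The number $b$ is the minimum of $\int_0^{t_n}J'^2+\sum_{j<n}\cR_jJ(t_j)^2$ under the conditions $J(0)=1$, $J(t_n)=0$, and $Y$ is the minimizer. Differentiating this minimum gives
\[
db=\sum_{j<n}Y(t_j)^2\,d\cR_j-\sum_{j\le n}(y_{j-1}^2-y_j^2)\,dt_j .
\]
Evaluate this on a horizontal vector with $J,J'\ge0$ at time $0$, and hence at all later times. The Wronskian $W=YJ'+J|Y'|$ is constant. So $YJ'\le W$ and $J|Y'|\le W$, and Lemma~\ref{clock}(c) gives $Y(t_j)J(t_j)\le C|q_j|W$. We also have
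\[
|d\cR_j|\le\cR_j\big(3|d\rr_j|/|q_j|+|d\varphi_j|/\cos\varphi_j\big).
\]
Together with \eqref{var}, these bounds give
\[
|db|\le CW\sum_{j\le n}\frac{y_{j-1}-y_j}{\cos\varphi_j}.
\]
Use this for $(J,J')=(\lambda,0)$ and $(0,\lambda^2)$, for which $W\le\Lambda\lambda^2$. Since $\partial_sb=b^2$, formula \eqref{lift} then yields
\begin{equation}\label{grad}
|\nabla\beta^s|\le C\Lambda^C\Big(1+\sum_{j\le n}\frac{y_{j-1}-y_j}{y_0}\,\frac{\lambda^2}{\cos\varphi_j}\Big).
\end{equation}

In the $k$th window, the ratios $(y_{j-1}-y_j)/y_0$ have sum at most $Ce^{-ck}$. By Lemma~\ref{runs}(a) and \eqref{window}, the inner collisions of the window contribute at most $C\Lambda^2e^{-ck+C\sqrt k}$ to the sum in \eqref{grad}. The outer ones contribute at most this amount times $\sum(\ell_j^2\cos\varphi_j)^{-1}$, the sum being over the outer collisions of the window. By invariance of the flux,
\[
\int_\cD\sum(\ell_j^2\cos\varphi_j)^{-3/2}d\xi\le\frac{C\Lambda^2}{\lambda^3}\int_{|q|\ge c\rho_k}\int_{\cos\varphi\le C|q|^{-2}}\frac{d\varphi\,d\rr}{|q|^3\sqrt{\cos\varphi}}\le\frac{C\Lambda^2}{(\lambda\rho_k)^3}.
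\]
Summing the $L^{3/2}$ norms over $k$ gives the first bound in (a).

\medskip\noindent\emph{Step 2: the jumps.}
At a point of $\cS_j$, let $Y_1$ and $Y_2$ solve \eqref{jacobi} with data $(0,-1)$ and $(1,0)$ at time $t_j^-$. Nearby orbits have the same first $j-1$ walls, and their solutions satisfy $Y>0>Y'$ at any fixed time before $t_j$. So all limit values of $b$ at this point lie between $-Y_1'(0)/Y_1(0)$ and $-Y_2'(0)/Y_2(0)$. These numbers differ by $1/(Y_1(0)Y_2(0))$, because the Wronskian is $1$.

Parametrize $\cS_j$ by the arclength $\rr$ of the tangency point. The horizontal lift of its tangent vector is $\pm K_jY_1$. So this tangent vector has length at most $C\Lambda^2K_jY_1(0)/\lambda$, and its direction is that of $E^s$ computed with $n=j$. By Lemma~\ref{clock}(c), $Y_2(0)\ge ce^{c\sigma_j}$. Consequently the jumps caused by tangencies in the $k$th window have total mass at most
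\begin{equation}\label{jump}
C\Lambda^4\lambda^{-2}e^{-ck}\int_{|q|\ge c\rho_k}K\,d\rr\le C\Lambda^Ce^{-ck+C\sqrt k}.
\end{equation}
This completes (a).

\medskip\noindent\emph{Step 3: proof of (b).}
By \eqref{jump}, it suffices to cover the points of the sets $\cS_j$ with $\sigma_j\le k$.

First we count the possible sequences of walls up to the tangency. Split such a sequence according to blocks, with $N_1,N_2,\dots$ collisions. Each piece is determined by its length and its first two walls. Every piece is a complete block, or a single collision, or has bounded length; the last case can occur at the start of a core box. Lemmas~\ref{runs}(b) and~\ref{clock}(a) give $\sum_i(1+\log N_i)\le Ck$. Since $16\sum_{N\ge1}(eN)^{-4}<1$, there are at most $Ce^{Ck}$ such sequences.

The last flight before a tangency at $q$, measured from the box if $j=1$, has length at least $c|q|$. For $j\ge2$ this holds because the tangent at $q$ stays in the same quadrant for a distance $|q|$. Cut the walls into arcs of length at most $c'|q|$, with $c'$ small. By \eqref{window}, only $O(k)$ arcs are relevant.

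Consider points $\xi,\xi'$ with the same sequence of walls, whose tangencies lie in the same arc and have the same orientation. Follow the quantity $\Pi=(v-v')\cdot(q-q')$ along their orbits, comparing corresponding collisions. At the box,
\[
\Pi=\lambda(\xi_1-\xi_1')\sin\big(\lambda^2(\xi_2-\xi_2')\big).
\]
Flights of lengths $l,l'$ increase $\Pi$ by $(l+l')(1-v\cdot v')$. Reflections do not decrease $\Pi$, by convexity of the walls. At the tangencies, the direction of the chord lies between $v$ and $v'$, so $|\Pi|\le|q-q'|(1-v\cdot v')$. This is at most the increase during the last flights. Therefore $\Pi\le0$ at the box. Each class of points thus lies in one decreasing graph, which proves (b).

\medskip\noindent\emph{Step 4: proof of (c).}
By H\"older's inequality, the gradient contributes at most $C\gamma^{1/3}$. The function $d$ defining $\Gamma$ is monotone along every decreasing graph. Along the arcs of $\cS_j$, whose slopes lie in $[-C,-c]$, it varies at a rate at least $c$. As $\beta^s$ is bounded, each graph in (b) carries mass at most $C\gamma$ in $\Gamma_\gamma$. Hence
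\[
|\DD\beta^s|(\Gamma_\gamma)\le C(\gamma^{1/3}+e^{Ck}\gamma+e^{-ck}).
\]
Take $k$ to be a small multiple of $\log(1/\gamma)$.
\end{proof}

We record the regularity of observables on patches. For bounded $r$, the position $q_r$ is a continuous semi-algebraic function of $(p,\tan(\theta/2))$. The same holds for $v_r$ wherever $q_r\notin\partial Q$. On coordinate lines, their components have a bounded number of intervals of monotonicity. It follows that past and future observables restrict to continuous functions in $W^{1,1}_{\rm loc}(\cD)$. For such a function $F$ and a bounded vector field $E$ of bounded variation, mollifying $F$ shows that
\begin{equation}\label{product}
\dv(FE)=F\dv E+EF\,d\xi,\qquad\text{where }EF=E\cdot\nabla F .
\end{equation}
Finally, \eqref{lift} and the monotonicity of $Y$ and $|Y'|$ show that a future observable with constant $A$ satisfies
\begin{equation}\label{reg}
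|E^sG|\le C\Lambda^CA .
\end{equation}
The same bound holds for $E^uF$ if $F$ is a past observable.

\section{Proof of the smoothing estimate (Proposition~\ref{smooth})}\label{sec:smooth}

Fix a smooth even probability density $\kappa$ supported in the unit disc, with $\widehat\kappa\ge0$. Write $\kappa_\delta=\delta^{-2}\kappa(\cdot/\delta)$ and $F_\delta=F*\kappa_\delta$. The next lemma is a quantitative div--curl lemma.

\begin{lemma}\label{divcurl}
On a patch, let $F,G\in W^{1,1}\cap C_c(\cD)$ satisfy $|F|,|G|\le1$ and $\|E^uF\|_1+\|E^sG\|_1\le A$, where $A\ge1$. If $\delta\le1$ is smaller than the distance from their supports to $\partial\cD$, then
\[
\Big|\int(F-F_\delta)G\,d\xi\Big|\le C\Lambda^C(A\delta)^{1/2}.
\]
\end{lemma}

\begin{proof}
The determinant $E^u\times E^s=-(\beta^u+\beta^s)$ has modulus at least $c/\Lambda$. Set $\widetilde E=E^u/(E^u\times E^s)$, $\mathbf a=F\widetilde E$ and $\mathbf b=GE^s$. Then $\mathbf a\times\mathbf b=FG$.

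By Proposition~\ref{BV}(a) and \eqref{product}, $\dv\mathbf a$ and $\dv\mathbf b$ are measures of mass at most $C\Lambda^CA$. Moreover, $\mathbf a_\delta-F_\delta\widetilde E$ has $L^1$ norm at most $\delta|\DD\widetilde E|(\cD)\le C\Lambda^C\delta$ on the support of $G$. So it suffices to bound
\[
\Big|\int(\mathbf a-\mathbf a_\delta)\times\mathbf b\,d\xi\Big|\le C\int\frac{\min(1,\delta|k|)}{|k|}\Big(|k\cdot\widehat{\mathbf a}|\,|\widehat{\mathbf b}|+|\widehat{\mathbf a}|\,|k\cdot\widehat{\mathbf b}|\Big)dk .
\]
Pair the measure $\dv\mathbf a$ with its convolution by a Gaussian of width $1/N$. This convolution is bounded by $CN\|\mathbf a\|_\infty$. Hence $\int_{|k|\le N}|k\cdot\widehat{\mathbf a}|^2dk\le C\Lambda^CAN$ for every $N>0$. Summing over dyadic $N$ gives
\[
\int\min(1,\delta|k|)^2|k|^{-2}|k\cdot\widehat{\mathbf a}|^2dk\le C\Lambda^CA\delta .
\]
The same holds for $\mathbf b$, and the Cauchy--Schwarz inequality concludes the proof.
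\end{proof}

\begin{proof}[Proof of Proposition~\ref{smooth}]
Let $\mathcal U$ be the set of points with $|q|<5t$, at distance more than $t^{-3}$ from the walls, whose direction makes an angle more than $t^{-2}$ with the axes. Flights through $\mathcal U$ stay in $\cB_{Ct}$. So each slice $\mathcal U\cap\{s=s_0\}$, with coordinates $(p,\theta)$ and $\theta\in(0,2\pi)$, is a patch with $\lambda=1$ and $\Lambda=t^3$.

Choose a $t^4$-Lipschitz function $\zeta$ with values in $[0,1]$, supported at distance at least $t^{-3}$ from the complement of $\mathcal U$, and equal to $1$ on $\cB_{4t}$ outside a set of measure $C/t$. Define
\[
P_\delta F=\zeta\cdot(\zeta F)_\delta ,
\]
where the convolution is taken in $(p,\theta)$ at fixed $s$. This operator is self-adjoint, and $0\le P_\delta\le1$ because $0\le\widehat\kappa\le1$. Part (a) follows from $|\partial_sF|\le A$ and the fact that the change of coordinates has derivatives $O(t)$.

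For (b), note that $\langle F,G\rangle=\langle\zeta F,\zeta G\rangle+O(1/t)$. Apply Lemma~\ref{divcurl} and \eqref{reg} on each slice, and integrate over $|s_0|\le5t$. This gives
\[
|\langle\zeta F-(\zeta F)_\delta,\zeta G\rangle|\le Ct^C(A\delta)^{1/2},
\]
which is at most $1/t$ if $C_0$ is large.
\end{proof}

\section{Proof of the rigidity estimate (Proposition~\ref{rigid})}\label{sec:rigid}

\subsection{A local estimate}

\begin{lemma}\label{hopf}
Consider a box and a compact set $\cD_0\subset\cD$. Let $F,G\in C(\cD)\cap W^{1,1}_{\rm loc}(\cD)$ satisfy $|F|,|G|,|E^uF|,|E^sG|\le1$ and $\|F-G\|_{L^1(\cD)}\le\eta$. With constants depending on $\cD_0$ but not on $\lambda$, the following hold.
\begin{itemize}
\item[(a)] $\|F-F_\delta\|_{L^1(\cD_0)}\le C(\delta^{1/4}+\eta^{1/2})$ for small $\delta$.
\item[(b)] For every smooth vector field $\Psi=a^uE^u+a^sE^s$ supported in $\cD_0$,
\[
\Big|\int\big(F\dv\Psi+a^uE^uF+a^sE^sG\big)\,d\xi\Big|\le C\|\Psi\|_{C^1}\eta^c .
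\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Let $\zeta\in C_c^\infty(\cD)$ have values in $[0,1]$ and equal $1$ near $\cD_0$. Since $0\le\widehat\kappa\le1$, Lemma~\ref{divcurl} gives
\[
\|\zeta F-(\zeta F)_\delta\|_2^2\le\int(\zeta F-(\zeta F)_\delta)\,\zeta F\,d\xi\le C(\delta^{1/2}+\eta).
\]
This proves (a), for every compact subset of $\cD$. The same bound holds for $G$.

For (b), assume $\|\Psi\|_{C^1}\le1$. Set $\delta=\eta^{1/3}$, $\gamma=\eta^{1/24}$, $\gamma'=\eta^{2/3}$ and $u=F_\delta$. Then $F-u$ and $G-u$ have $L^1$ norm at most $C\eta^{1/12}$ on the support of $\zeta$.

\medskip\noindent\emph{Step 1: $F$ and $G$ are close to $u$ near any graph.}
We claim that, for every increasing or decreasing graph $\Gamma$,
\begin{equation}\label{trace}
\frac1{\gamma'}\int_{\cD_0\cap\Gamma_{\gamma'}}\big(|F-u|+|G-u|\big)\,d\xi\le C\eta^{c_1},
\end{equation}
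for some $c_1>0$. Let $\Gamma=\{d=0\}$ be decreasing. Then $c\le E^ud\le C$ almost everywhere. The commutator identity of \cite{DL} reads
\[
E^uu(\xi)=\int\nabla\kappa_\delta(\xi-\xi')\cdot\big(E^u(\xi)-E^u(\xi')\big)F(\xi')\,d\xi'+\big(\kappa_\delta*\dv(FE^u)\big)(\xi).
\]
It shows that $\int_{\Gamma_\gamma}\zeta|E^uu|\,d\xi\le C|\DD\beta^u|(\Gamma_{2\gamma})+C\gamma$. Let $H=\zeta|F-u|$. By \eqref{product} and Proposition~\ref{BV}(c), we get $|\dv(HE^u)|(\Gamma_\gamma)\le C\gamma^c$.

Let $\psi$ be the odd piecewise linear function that rises from $0$ to $1$ on $[0,\gamma']$, falls to $0$ on $[\gamma',\gamma]$, and vanishes beyond $\gamma$. Testing $\dv(HE^u)$ against $\psi(d)$ gives
\[
\frac c{\gamma'}\int_{\Gamma_{\gamma'}}H\,d\xi\le\frac C\gamma\|H\|_1+C\gamma^c\le C\eta^c .
\]
Since $\|F-G\|_1/\gamma'\le\eta^{1/3}$, this proves \eqref{trace} for decreasing graphs. For increasing graphs, apply the same argument to $G$, $E^s$ and $G_\delta$, and use $\|G_\delta-u\|_1\le\eta$.

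\medskip\noindent\emph{Step 2: integration by parts away from the main jumps.}
Let $\{d_i=0\}$, $1\le i\le N$, be the graphs given by Proposition~\ref{BV}(b) for $\beta^s$ and $\beta^u$, with a parameter $k$. Thus $N\le Ce^{Ck}$. Set
\[
\omega=\prod_{i\le N}\min(1,|d_i|/\gamma').
\]
This Lipschitz function vanishes on the graphs, and equals $1$ outside a subset of $\cD$ of area $CN\gamma'$. Since $|\nabla u|\le C/\delta$,
\[
\int F\dv\Psi\,d\xi=-\int\omega\,(a^uE^uu+a^sE^su)\,d\xi+O(\eta^{1/12}+N\eta^{1/3}).
\]
The field $a^uE^u$ is a Lipschitz function of $(\xi,\beta^u,\beta^s)$. Hence
\[
\Big|\int\omega\,a^uE^u(u-F)\,d\xi\Big|=\Big|\int(F-u)\dv(\omega a^uE^u)\Big|\le C\big(N\eta^{c_1}+\eta^{1/36}+e^{-ck}\big).
\]
The first term comes from $\nabla\omega$, by \eqref{trace}. The second comes from the absolutely continuous part of $\DD(a^uE^u)$, by the $L^{3/2}$ bound and $\|F-u\|_{L^3}\le C\eta^{1/36}$. The third comes from the jumps outside the graphs.

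The same estimate holds for $\int\omega\,a^sE^s(u-G)\,d\xi$. Removing $\omega$ from $\int\omega\,(a^uE^uF+a^sE^sG)\,d\xi$ costs $CN\gamma'$. Taking $k$ to be a small multiple of $\log(1/\eta)$ proves (b).
\end{proof}

\subsection{Concluding the proof of Proposition~\ref{rigid}}

Set
\[
\eta=L^{-B_0},\qquad X_1=XL^{13},\qquad\Sigma=L^{B+B_0+1},
\]
and choose $B'$ so that $T\ge X_1\Sigma^3$. Let $F=\cA(U_-\circ\phi_{-T})$ and $G=\cA(U_+\circ\phi_T)$. We consider the core boxes and the horn boxes with $\lambda^{-3}\le CX_1$. There are $O(L)$ of them. On such a box, put
\[
F^{(i)}(\xi,\tau)=\partial_\tau^i\big[F(\phi_\tau z(\xi))\big],\qquad0\le i\le2,
\]
and define $G^{(i)}$ in the same way. These functions are bounded by $CL^{20i}$.

The time $\tau$ ranges over $I=[-C_1X_1,C_1X_1]$, where $C_1$ is an arbitrary fixed constant. We write $f_1\approx f_2$ if, for every $C_1$ and all large $t$, the mean of $|f_1-f_2|$ over $(\xi,\tau)\in\cD'\times I$ is at most $L^C\eta^c$. The exponents $C,c$ will not depend on $B$ or $B_0$.

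\medskip\noindent\emph{Step 1: discarding orbits with too little contraction.}
Let $h(q)\in[0,1]$ be Lipschitz, equal to $1$ for $|q|\le2X_0$, and zero for $|q|\ge3X_0$. Let $\Phi(x)=\min(1,(x-1)_+)$. On the box, define
\[
\Xi^\pm=\Phi\Big(\frac1\Sigma\int_0^{T/2}h\circ\phi_{\pm r}\,dr\Big).
\]
A flight that meets the support of $h$ has clock at least $c$, and spends a bounded time in that support. Lemma~\ref{clock}(c) therefore gives $|E^s\Xi^+|\le C/\Sigma$. It also shows that, where $\Xi^+\ne0$, we have $Y+|Y'|\le Ce^{-c\Sigma}$ after time $T/2$. This bound beats the Lipschitz constant $\exp(L^B)$ of $U_+$. By \eqref{lift}, for $i=0,1$,
\begin{equation}\label{deriv}
\begin{aligned}
E^s(\Xi^+G^{(i)})&=-\lambda^3\xi_1E^s_2\,\Xi^+G^{(i+1)}+O(L^{20}\eta),\\
E^u(\Xi^-F^{(i)})&=-\lambda^3\xi_1E^u_2\,\Xi^-F^{(i+1)}+O(L^{20}\eta).
\end{aligned}
\end{equation}

Each block, together with the next flight, adds at least $c$ to the integral of $h$, and lasts at most $C\ell^3$. So for $N=\lceil C\Sigma\rceil$ we have $\Xi^+=1$, unless one of the first $N$ blocks has $\ell^3>cT/N$. This does not happen for the first block. The flux entering such blocks is at most $CN/T$. For $i\ge2$, the map from the box to the first collision of the $i$th block preserves flux and has bounded multiplicity. Hence the set $\{\Xi^+\ne1\}$ has area at most
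\[
C\lambda^{-3}N^2/T\le C/\Sigma\le\eta .
\]
The same holds for $\Xi^-$.

\medskip\noindent\emph{Step 2: constancy on each box.}
The map $(\xi,\tau)\mapsto\phi_\tau z(\xi)$ on $\cD\times I$ has Jacobian $\lambda^3$ and multiplicity at most $C\lambda^3|I|$. So the hypothesis of the proposition implies that
\[
\eta(\tau):=\eta+\sum_{i\le2}\|F^{(i)}(\cdot,\tau)-G^{(i)}(\cdot,\tau)\|_{L^1(\cD)}
\]
has mean at most $CL^{40}\eta$ over $I$.

For $i=0,1$, apply Lemma~\ref{hopf} to $L^{-41}\Xi^-F^{(i)}$ and $L^{-41}\Xi^+G^{(i)}$. Take $\cD_0$ to be a fixed compact neighbourhood of $\overline{\cD'}$. Using \eqref{deriv} and $a^uE^u_2+a^sE^s_2=\Psi_2$, we obtain
\begin{equation}\label{weak}
\int F^{(i)}\dv\Psi\,d\xi=\lambda^3\int\xi_1\Psi_2F^{(i+1)}d\xi+O\big(L^C\|\Psi\|_{C^1}\eta(\tau)^c\big).
\end{equation}

Now we use the non-integrability of the horizontal planes. Let $\psi$ be a test function. Apply \eqref{weak} with $i=0$ and $\Psi=(-\partial_2\psi,\partial_1\psi)$. Then apply it with $i=1$ and $\Psi=(\xi_1\psi,0)$. We find that
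\[
\lambda^3\int\xi_1\partial_1\psi\,F^{(1)}d\xi\qquad\text{and}\qquad\int(\psi+\xi_1\partial_1\psi)F^{(1)}d\xi
\]
are both $O(L^C\|\psi\|_{C^2}\eta(\tau)^c)$. Hence so is $\lambda^3\int\psi F^{(1)}d\xi$. Going back to \eqref{weak}, we get
\[
\int F^{(0)}\dv\Psi\,d\xi=O\big(L^C\|\Psi\|_{C^2}\eta(\tau)^c\big).
\]
Taking translates of $\kappa_\delta$ as test functions gives, on $\cD'$,
\[
|\nabla F^{(0)}_\delta|+\lambda^3|F^{(1)}_\delta|\le L^C\delta^{-4}\eta(\tau)^c .
\]
Choose $\delta=\eta^{c/5}$, use Lemma~\ref{hopf}(a), and average over $\tau$. Let $u_z(\tau)$ be the mean of $F^{(0)}(\cdot,\tau)$ over $\cD'$. As $\cD'$ is connected, we conclude that
\begin{equation}\label{const}
G^{(0)}\approx F^{(0)}\approx u_z,\qquad\lambda^3u_z'\approx0 .
\end{equation}

\medskip\noindent\emph{Step 3: comparison between boxes and between times.}
Two horn boxes with the same direction and consecutive indices overlap in a fixed proportion of their inner domains. So their functions $u_z$ agree up to $\approx$. For the core boxes and the horn boxes of index $j_0$, \eqref{const} gives $u_z'\approx0$. Thus $F(\phi_\tau\,\cdot)$ is close in mean to $u_z(\tau)$ on the whole thickening. Comparing on the intersections of thickenings, and chaining $O(L)$ comparisons, we find one function $u$ with values in $[0,1]$ such that $u_z\approx u$ for all boxes, and $u'\approx0$.

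Let $8^{j_1}\asymp X_1$ and $j_0+C\le j\le j_1$. By Lemma~\ref{runs}, the orbit of a point $z(\xi)$, $\xi\in\cD'$, of a horn box of index $j$ crosses $\{s=0\}$ on its next pass after a time $r(\xi)\asymp8^j$. It does so in the inner domain of a horn box of index $j+O(1)$. This map is injective and preserves flux. So \eqref{const}, used at both ends, gives $u(\tau)\approx u(\tau-r(\xi))$. In particular, there is $r_j\asymp8^j$ with $u(\cdot+r_j)\approx u$.

Every $r\in[0,C_1X_1]$ is the sum of $O(L)$ numbers $r_j$ and a bounded remainder. Since $u'\approx0$, it follows that $u(\cdot+r)\approx u$ uniformly in $|r|\le C_1X_1$. Averaging over $r$, we obtain a constant $a\in[0,1]$ with $u\approx a$. Thus
\begin{equation}\label{final}
G^{(0)}\approx a\qquad\text{on every box considered.}
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
For $0\le\tau\le X$ we have $\phi_\tau\cB_{2X}\subset\cB_{3X}$. Therefore
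\[
\int_{\cB_{2X}}|G-a|\le\frac1X\int_0^X\int_{\cB_{3X}}|G\circ\phi_{-\tau}-a|\,d\mu\,d\tau .
\]
The passes in the sets $\Omega_j$ with $j>j_1$ have total flux at most $C/X_1$. By Lemma~\ref{runs}(b), each of them, together with the following run, spends a time at most $CX$ in $\cB_{3X}$. So these sets contribute at most $CL^{-13}$.

Each of the sets $\Omega_*$ and $\Omega_j$, $j\le j_1$, is covered by the points $\phi_rz(\xi)$, with $\xi\in\cD'$ and $|r|\le C\lambda^{-3}$, of boundedly many boxes. By \eqref{final}, each contributes at most $C(X_1/X)L^C\eta^c$. Altogether,
\[
\int_{\cB_{2X}}|G-a|\le CL^{-13}+L^{C-cB_0}.
\]
As the exponents $C$ and $c$ do not depend on $B_0$ or $B$, we can fix $B_0$ so that this is at most $L^{-11}$. \qed

\appendix

\section{Proof of the estimates on runs (Lemma~\ref{runs})}\label{app}

By symmetry, consider the horn along the positive $x$-axis. Let $x_n$ be the abscissas of the collisions of a run. Set $u_n=1/x_n$ and $\alpha_n=\arctan u_n^2$. Let $\gamma_n\in[0,\pi]$ be the angle between the outgoing velocity and the tangent pointing into the horn, so that $\cos\varphi_n=\sin\gamma_n$. The outgoing and incoming flights make angles $\vartheta_n=\gamma_n+\alpha_n$ and $\vartheta_{n-1}=\gamma_n-\alpha_n$ with the positive $x$-axis. In particular, $\vartheta_n=\vartheta_{n-1}+2\alpha_n$.

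Within the run, $x_{n+1}-x_n=(u_n+u_{n+1})\cot\vartheta_n$, that is,
\begin{equation}\label{step}
(u_n-u_{n+1})\sin\vartheta_n=u_nu_{n+1}(u_n+u_{n+1})\cos\vartheta_n .
\end{equation}
We use the adiabatic invariant
\[
w_n=\frac{u_n\sin\gamma_n}{\cos\alpha_n}=u_n(\sin\vartheta_n-u_n^2\cos\vartheta_n)=u_n(\sin\vartheta_{n-1}+u_n^2\cos\vartheta_{n-1}).
\]
By \eqref{step}, it satisfies the exact identity
\begin{equation}\label{adiab}
w_{n+1}-w_n=(u_n+u_{n+1})(u_n-u_{n+1})^2\cos\vartheta_n .
\end{equation}

Call step $n$ \emph{inward} if $\vartheta_n\le\pi/2$. The next collision then belongs to the run. Since $\vartheta_n\ge\alpha_n$, \eqref{step} gives $(\sqrt2-1)u_n\le u_{n+1}\le u_n$. By \eqref{adiab}, $0\le w_{n+1}-w_n\le u_n^3-u_{n+1}^3$. If $u_n\le1$, then also $w_{n+1}\ge u_{n+1}\sin\alpha_n\ge cu_n^3$. So if the steps $n,\dots,m-1$ are inward and $u_n\le1$, then
\begin{equation}\label{sandwich}
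c(w_n+u_n^3)\le w_{n+1}\le w_m\le w_n+u_n^3 .
\end{equation}

Start from a collision with $x\ge X_0$. Reversing time if necessary, assume that its incoming angle is at most $\pi/2$. By \eqref{sandwich}, the numbers $u_n\ge w_n/\sqrt2$ stay bounded below along inward steps. So we reach a collision $m$ with $\vartheta_{m-1}\le\pi/2\le\vartheta_m$. It is the deepest collision of the run. As $|\gamma_m-\pi/2|\le\alpha_m$, we have $w_m\asymp u_m=\ell^{-3}$. Every collision increases $\vartheta$ by at least $2\alpha_m$, so the run has at most $C\ell^6$ collisions. Number them from $1$. The steps before $m$ are inward, and those after $m$ are inward for reversed time. It therefore suffices to study $n\le m$.

If $n<m$ and $u_n\le1$, then \eqref{sandwich} gives $u_n\le C/\ell$ and $w_{n+1}\asymp\ell^{-3}$. Since $u_{n-1}\le3u_n$, a downward induction shows that these bounds hold for all $n<m$ when $X_0$ is large. Thus $\sin\gamma_n\ge cw_n/u_n\ge c\ell^{-2}$ for $1<n\le m$.

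Say that the first collision is on the upper wall. The incoming flight does not start on the lower right wall, so its height at $x=x_1/2$ is at least $-2u_1$. Hence $-u_1^2\le\tan\vartheta_0\le6u_1^2$, and $w_1\le7u_1^3$. In particular $m>1$, and \eqref{sandwich} gives $u_1\asymp1/\ell$. The incoming line $y=y_0+x\tan\vartheta_0$ has $y_0=u_1-u_1^{-1}\tan\vartheta_0$, so $\max(|y_0|,|\vartheta_0|^{1/2})\asymp u_1$. The incoming flight is therefore a pass of scale $\asymp1/\ell$. This proves (a).

A flight of the run has length at most $|x_{n+1}-x_n|+u_n+u_{n+1}$. If it meets $\cB_\rho$, both of its ends have $x\le3\rho$. Moreover
\[
\sum_{x_n\le3\rho}u_n\le3\rho\sum_nu_n^2\le C\rho\sum_n\alpha_n\le C\rho .
\]
So the time spent in $\cB_\rho$ is at most $C\rho$. Taking $\rho=2\ell^3$ bounds the duration from above. The lower bound holds because $x$ grows from order $\ell$ to $\ell^3$. This proves (b).

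For (c), recall that $\cR=4/(|q|^3\cos\varphi)$. So the bound on $\cR$ amounts to $|q-q'|\cos\varphi\le C/|q|$ at both ends. A flight inside a deep run has $|q|\asymp|q'|$ and length $(u_n+u_{n+1})/\sin\vartheta_n$, and at both ends $\cos\varphi\le2\sin\vartheta_n$. A pass has length $\asymp|q|\asymp|q'|$, and at both ends $\cos\varphi\le C|q|^{-2}$. Every other flight lies in a fixed bounded region, in which the walls are a positive distance apart. In all three cases (c) follows. \qed

\end{document}
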